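\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\out}{out}

\title{An exact upper bound theorem for centrally symmetric $4$-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all sufficiently large $n$, we determine the largest possible face numbers of a centrally symmetric $4$-polytope with $2n$ vertices. Such a polytope has at most $\lfloor 3n^2/2\rfloor+n-4$ edges, and an explicit construction attains this bound. As a consequence, we obtain a complete description of the $f$-vectors of centrally symmetric simplicial $4$-polytopes with many vertices.
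\end{abstract}

\maketitle

\section{Introduction}

In 1970, McMullen~\cite{M} determined the largest possible face numbers of a $d$-polytope with a given number of vertices. In 1975, Stanley~\cite{St75} showed that simplicial spheres obey the same bounds. Under central symmetry, polytopes and spheres behave differently. Gr\"unbaum~\cite[p.~116]{G} observed that a \emph{centrally symmetric} (cs) $4$-polytope with at least $12$ vertices has two non-antipodal vertices that do not span an edge. In contrast, Jockusch~\cite{J} constructed cs $3$-spheres with $2n$ vertices and all $2n^2-2n$ possible edges, and Novik and Zheng~\cite{NZ} settled the upper bound problem for cs spheres in every dimension.

For cs polytopes, much less is known. In 2008, Barvinok and Novik~\cite{BN} proved that a cs $4$-polytope with $2n$ vertices has at most $15n^2/8$ edges. Four clusters of points on a curve studied by Smilansky~\cite{Sm} give $3n^2/2-O(n)$ edges, see Barvinok, Lee and Novik~\cite{BLN}. Novik's survey~\cite[Section 4]{N} records these bounds, notes the lack of a plausible conjecture, and asks for the actual value of the maximum.

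This problem belongs to the broader question of which cs spheres are \emph{cs-polytopal}, that is, isomorphic to boundaries of cs polytopes. Recently, Holleben and Yang~\cite{HY} gave a combinatorial obstruction to cs-polytopality for Bier spheres, which have few vertices relative to their dimension. We work at the other extreme, with the dimension fixed and many vertices. Our main result solves the upper bound problem exactly in dimension $4$, the first dimension in which it is nontrivial.

\begin{theorem}\label{t:main}
There is an $n_0$ such that, for $n\ge n_0$, every cs $4$-polytope with $2n$ vertices satisfies
\[
f_1\le \lfloor 3n^2/2\rfloor+n-4,\qquad f_2\le 2\lfloor 3n^2/2\rfloor-2n-8,\qquad f_3\le \lfloor 3n^2/2\rfloor-n-4 .
\]
For each such $n$, some simplicial cs $4$-polytope attains all three bounds.
\end{theorem}

Together with Stanley's lower bound~\cite{St87}, this identifies all restrictions that cs-polytopality places on the face numbers of a large $3$-sphere.

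\begin{theorem}\label{t:fvec}
For $n\ge n_0$, the vectors $(f_0,f_1,f_2,f_3)$ of simplicial cs $4$-polytopes with $2n$ vertices are exactly the vectors $(2n,\,m,\,2m-4n,\,m-2n)$ with $m$ even and $8n-8\le m\le\lfloor 3n^2/2\rfloor+n-4$.
\end{theorem}

\begin{remark}
Some restriction on $n$ is necessary. There is a cs $4$-polytope with $10$ vertices and $40$ edges~\cite[p.~116]{G}, while the formula gives $38$. Our proof uses compactness and gives no explicit value of $n_0$.
\end{remark}

The extremal polytope is constructed in Section~\ref{s:construction}. For the upper bound, we study the graph that joins $\pm x$ to $\pm y$ when both $[x,y]$ and $[x,-y]$ are edges. Sections~\ref{s:frames} and~\ref{s:common} show that $m$ nodes with many common neighbors span at most $2m-3$ edges of this graph. The constant $3$ plays the same role as in M\"obius's theorem on three inflection points and in Levi's theorem~\cite{L} on triangles in line arrangements. Section~\ref{s:matchings} restricts the matchings in the graph. Section~\ref{s:proof} completes the proof by the stability method of Erd\H{o}s and Simonovits~\cite{Si} and a maximum degree argument in the style of Zykov. We close with questions in Section~\ref{s:future}.

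\section{Preliminaries}

\subsection{Double pairs and void pairs}
Let $P=-P\subset\R^4$ be a $4$-polytope with $2n$ vertices. Face numbers do not decrease under small perturbations~\cite[Section 5.3]{G}. We may therefore assume that $P$ is \emph{generic}: among pairwise non-antipodal vertices, any four are linearly independent and any five are affinely independent. Then $P$ is simplicial, $f_3=f_1-f_0$ and $f_2=2f_3$. So it suffices to consider $f_1$.

We call the vertices of $P$ \emph{points}, and we call the $n$ antipodal pairs \emph{nodes}. A node is named by either of its points. Two nodes $x,y$ are \emph{adjacent}, or form a \emph{double pair}, if both $[x,y]$ and $[x,-y]$ are edges of $P$. They form a \emph{void pair} if neither is an edge. For a set $S$ of nodes, $e(S)$ is the number of double pairs in $S$. If $V$ is the set of all nodes and $\omega$ is the number of void pairs, then
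\[
f_1(P)=2\Bigl(\binom n2+e(V)-\omega\Bigr).
\]
Thus Theorem~\ref{t:main} says that, for large $n$, the maximum of $e(V)-\omega$ is
\[
F(n):=\lfloor n^2/4\rfloor+n-2=\lfloor (n+2)^2/4\rfloor-3 .
\]

For each edge $[x,y]$, fix a linear functional $\varphi_{x,y}$ that equals $1$ at $x$ and $y$ and is less than $1$ at all other points. We arrange that $\varphi_{-x,-y}=-\varphi_{x,y}$, and that $\varphi_{x,y}$ takes distinct values at the points other than $\pm x,\pm y$. Choose as a basis four points whose determinant has the largest absolute value, and let $\|\cdot\|$ be the $\ell_1$-norm in this basis. Then $\|x\|\le4$ on $P$, and $|\varphi_{x,y}(v)|\le\|v\|$ for all $v\in\R^4$.

\subsection{Families and limits}
Most of our arguments concern a sequence of polytopes, whose index we suppress. The words \emph{bounded} and \emph{unbounded} (tending to infinity) and the symbols $O$, $o$, $\to$ refer to this sequence. We pass to subsequences without notice. In particular, points and functionals have limits, and $\bar x$ denotes the limit of $x$.

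A \emph{family} is an unbounded list of tuples of points, all of one fixed length. It is \emph{homogeneous} over a bounded set $E$ if the following conditions hold.
\begin{enumerate}
\item[(H1)] Each coordinate is either \emph{constant} or \emph{moving}. The node in a moving coordinate occurs in no other tuple.
\item[(H2)] For a moving coordinate $x$, all points $x_r$ tend to one limit $\bar x$, and all unit vectors $(x_s-x_r)/\|x_s-x_r\|$ with $r<s$ tend to one limit $d_x$.
\item[(H3)] Take points, with signs, from $E$ and from given coordinates. The signs of their determinants, and which pairs of them span edges, depend only on the relative order of the indices.
\end{enumerate}
By the sunflower lemma~\cite{ER} and Ramsey's theorem, every family has a homogeneous subfamily. By the product Ramsey theorem~\cite{GRS}, two families can be made \emph{jointly homogeneous}: (H3) then holds for both together, with reference to the order within each family. We always discard the first and last tuples. Comparing $x_r$ with these tuples gives one more property.
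\begin{enumerate}
\item[(H4)] If $x$ is moving, then $\varphi_{\pm x_r,y}(d_x)\to0$ for every edge $[\pm x_r,y]$.
\end{enumerate}
A \emph{matching family} is a homogeneous family of double pairs $(a_r,j_r)$ in which both coordinates move.

Let $x,y,z$ be pairwise adjacent. If $x$ comes from a moving coordinate and $d_x\in\spn(\bar x,\bar y,\bar z)$, we call $x$ an \emph{apex} of the triple.

\begin{lemma}\label{l:apex}
If $x,y,z$ are pairwise adjacent, then $\bar x,\bar y,\bar z$ are linearly independent. If $x$ is an apex, then $d_x$ is parallel to $\bar y+\bar z$ or to $\bar y-\bar z$. The triple has at most one apex.
\end{lemma}

\begin{proof}
Suppose the limits of $\varphi_{x,\pm y}$ and $\varphi_{x,\pm z}$ vanish on $v=\lambda\bar x+\mu\bar y+\nu\bar z$. Then $|\lambda|+|\mu|\le|\nu|$ and $|\lambda|+|\nu|\le|\mu|$, so $\lambda=0$ and $|\mu|=|\nu|$. Taking $v=0$ and permuting the three points proves independence. Taking $v=d_x$ proves the second statement.

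If $d_x\parallel\bar y-\varepsilon\bar z$, then $\varphi_{x,y}(z)$ and $\varphi_{-x,y}(z)$ both tend to $\varepsilon$. The limits of these two functionals cannot both vanish on $\bar x+\bar z$, nor both on $\bar x-\bar z$. So $y$ is not an apex.
\end{proof}

\section{The construction}\label{s:construction}

As in~\cite{BLN}, we use four clusters of points. We add two nodes that are adjacent to all others.

\begin{proposition}\label{p:construction}
For every $n\ge4$ there is a cs $4$-polytope with $2n$ vertices and at least $\lfloor 3n^2/2\rfloor+n-4$ edges.
\end{proposition}

\begin{proof}
Put $g(s)=1-\frac23s^2-s^4$ and
\[
a(s)=(g(s),s,s^3,s^2),\quad b(s)=(s^3,s^2,g(s),s),\quad w=(\tfrac14,1,\tfrac14,1),\quad w'=(\tfrac14,-1,-\tfrac14,1).
\]
Take $\lfloor n/2\rfloor-1$ points on $a$ and $\lceil n/2\rceil-1$ points on $b$, with parameters in $(-\epsilon,\epsilon)$. Add $w$, $w'$ and all negatives. A functional $\varphi=(c_1,c_2,c_3,c_4)$ satisfies
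\[
\varphi(a(s))=c_1+c_2s+(c_4-\tfrac23c_1)s^2+c_3s^3-c_1s^4 .
\]
The following functionals expose edges when $\epsilon$ is small. Limits here refer to $\epsilon\to0$.
\begin{enumerate}
\item For $[a(s_1),a(s_2)]$, require $\varphi(a(s))=1-c_1(s-s_1)^2(s-s_2)^2$. Then $\varphi\to(1,0,0,\frac23)$, which is $0$ at $b(0)$ and $\frac{11}{12}$ at $w$ and $w'$.
\item For $[a(s_1),\pm b(s_2)]$, require the value $1$ at both points and the value $0$ on both tangent vectors. Then $\varphi\to(1,0,\pm1,0)$. So $\varphi$ is strictly concave along both arcs, and its limit is at most $\frac12$ in absolute value at $w$ and $w'$.
\item For the edges from $a(s_1)$ to $w$, $w'$, $-w$, $-w'$, require the value $1$ at both ends and the value $0$ on the tangent vector, and set $c_3=\frac12,-\frac12,-\frac12,\frac12$, respectively. The limits are $(1,0,\pm\frac12,\frac58)$ and $(1,0,\mp\frac12,-\frac98)$. In each case $\varphi$ is strictly concave along $a$. Its limit has absolute value $\frac12$ at $b(0)$, and $\frac34$ at the other one of $w,w'$.
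\item For $[w,w']$ and $[w,-w']$, take $(0,0,0,1)$ and $(0,1,0,0)$.
\end{enumerate}
Exchanging the first two coordinates with the last two exchanges $a$ and $b$, fixes $w$, and negates $w'$. This gives the analogues of (1) and (3) for $b$. Hence $\omega=0$ and $e(V)\ge\lfloor (n-2)^2/4\rfloor+2(n-2)+1=F(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fvec}, assuming Theorem~\ref{t:main}]
The number of edges is even, and it is at least $8n-8$ by~\cite{St87}. This value is attained by symmetrically stacking a crosspolytope.

The cs configurations of $2n$ points in strictly convex position form a connected open set. Indeed, each of them lies on the unit sphere of a strictly convex norm, which we can deform linearly into the Euclidean norm while rescaling the points. Join a minimizer to a maximizer by a generic path in this set. At any moment, the only possible nonsimplicial facets are two antipodal triangular bipyramids. So $f_1$ changes by $0$ or $\pm2$ between consecutive generic configurations, and every even intermediate value occurs.
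\end{proof}

\section{Frames and tangents}\label{s:frames}

\subsection{Sides of an edge}
Fix points $b,b'$ from different nodes and put $d=b'-b$. Modulo $\spn(b,b')$, the points of the other nodes span distinct rays in a plane. We regard them as points of an oriented circle. We say that $y$ is \emph{ahead} of $x$ if it is reached from $x$ in less than half a turn. For $p\in\{b,b'\}$, write
\begin{equation}\label{e:coords}
u=\alpha x+\beta y+\gamma p+\zeta d .
\end{equation}
The point $u$ is \emph{between} $x$ and $y$ if $\alpha,\beta>0$. It is \emph{above} $xy$ as seen from $p$ if $\zeta>0$, and \emph{below} if $\zeta<0$. The side does not depend on the signs of $x$ and $y$, and $-u$ lies on the opposite side. We will often use the following consequence of \eqref{e:coords}:
\begin{equation}\label{e:exchange}
\text{if $\beta>0$, then $u$ is below $xy$ if and only if $y$ is above $xu$.}
\end{equation}

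\begin{lemma}\label{l:side}
Let $[x,y]$ be an edge and let $u$ lie between $x$ and $y$. If $\varphi_{x,y}(d)>0$ and $[u,b]$, $[u,-b']$ are edges, then $u$ is below $xy$ as seen from $b$ or from $b'$. If $\varphi_{x,y}(d)<0$ and $[u,b']$, $[u,-b]$ are edges, then $u$ is above $xy$ as seen from $b$ or from $b'$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first statement. The functionals $\delta^+=\varphi_{x,y}-\varphi_{u,b}$ and $\delta^-=\varphi_{x,y}-\varphi_{u,-b'}$ are positive on $x,y,d$ and negative on $u$. Moreover, $\delta^+(b)<0<\delta^-(b')$. Hence some convex combination $\delta$ of them vanishes at some $p\in[b,b']$. Applying $\delta$ to \eqref{e:coords} with this $p$ gives $\zeta<0$. Since $\zeta$ is an affine function of $p$, it is negative at $b$ or at $b'$.
\end{proof}

We call $(b,b')$ a \emph{frame} for a set $S$ of nodes if $b$ and $b'$ are adjacent to all of $S$, and $\det(b,x,y,u)$ and $\det(b',x,y,u)$ have the same sign for all distinct $x,y,u\in S$. In a frame we consider only the points of $S$. Sides are then the same from $b$ and from $b'$. By Lemma~\ref{l:side}, the arc between the ends of an edge is \emph{one-sided}: its points are all above or all below.

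A \emph{tangent} starting at $x$ is a pair $(x,y)$ such that $y$ is ahead of $x$ and every other point ahead of $x$ is below $xy$. By \eqref{e:exchange}, at most one tangent starts at each point. So at most two start at each node. The points $\pm x,\pm y$ cut the circle into four arcs, and antipodal arcs lie on opposite sides. Hence the pair of nodes $xy$ has a tangent if and only if these arcs are one-sided.

For a double pair, there is exactly one way to name its points $x,y$ so that $y$ is ahead of $x$ and $\varphi_{x,y}(d)$, $\varphi_{-x,y}(d)$ are both positive. In a frame this $(x,y)$ is a tangent, and we call it \emph{the} tangent of the double pair.

\begin{lemma}\label{l:sparse}
There are constants $h,C$ such that $e(S)\le C|S|$ whenever $S$ has $h$ common neighbors.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_h$ be common neighbors, and fix a double pair in $S$. Color each $p<q$ by the ordered pair $(x,y)$ that $(b_p,b_q)$ assigns to it as above. There are eight colors, so for large $h$ there is a monochromatic triangle. Suppose two double pairs have the same triangle, with colors $(x,y)$ and $(x,y')$. Two vertices of the triangle form a frame for $\{x,y,y'\}$, and in it two tangents start at $x$. This is impossible, so $e(S)\le2\binom h3|S|$.
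\end{proof}

\begin{lemma}\label{l:two}
In a frame $(b,b')$, let $x$ lie between $w$ and $w'$, and suppose the pairs $xw$ and $xw'$ have tangents starting at $\pm x$. Modulo $\spn(b,x)$, the vector $d$ is a combination of $w,w'$ with coefficients of equal sign, and every point other than $\pm x,\pm w,\pm w'$ has coefficients of opposite signs. Moreover, the arc between $w$ and $w'$ is one-sided.
\end{lemma}

\begin{proof}
We have $x=\alpha w+\beta w'+\gamma b+\zeta d$ with $\alpha,\beta>0$, which gives the claim about $d$. Regard $d$ as vertical in the plane $\R^4/\spn(b,x)$. The two tangents have the largest and the smallest slope, which gives the claim about the other points. Finally, let $u=\xi x+\lambda w+\lambda'w'+\gamma'b$ be another point between $w$ and $w'$. Then $\lambda+\xi\alpha$ and $\lambda'+\xi\beta$ are positive while $\lambda\lambda'<0$. So $\xi>0$, and $u$ is on the same side of $ww'$ as $x$.
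\end{proof}

\subsection{Zigzags}
Fix a frame for $S$ and a graph $\Gamma$ on $S$ with one chosen tangent for each of its edges. Put $\tau(x)=y$ if $(x,y)$ is chosen, and call $x$ \emph{free} if $\tau(x)$ is undefined. The number of edges of $\Gamma$ is $2|S|$ minus the number of free points. A \emph{zigzag} $x_0,x_1,\dots$ alternates between forward steps $x\mapsto\tau(x)$ and backward steps $x\mapsto-\tau(x)$ until it reaches a free point. It may begin with either kind of step.

\begin{lemma}\label{l:zigzag}
\leavevmode
\begin{enumerate}
\item In a zigzag, $x_{i+2}$ lies between $x_i$ and $x_{i+1}$. In particular, every zigzag ends.
\item If $|S|\ge2$, there are three free points, so $\Gamma$ has at most $2|S|-3$ edges. Given any two nodes, each of these free points can be reached from one of them by at most two zigzags and changes of sign.
\item There is an absolute constant $\rho$ such that every zigzag has at most $\rho$ steps, provided that all but at most one of the edges of $\Gamma$ are double pairs.
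\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y=\tau(x)$ and $v=\tau(y)$. Then $v\ne-x$, since each pair has only one chosen tangent. If $v$ were between $y$ and $-x$, it would be below $xy$. Then $-x$ would be above $yv$, although it is ahead of $y$. So $-v$ is between $x$ and $y$. Reversing the circle and exchanging above with below gives the other case.

(2) A first zigzag ends at a free point $p$. If $-p$ is not free, its two zigzags end in the two open half circles bounded by $\pm p$, and we are done. Otherwise, take a given node $x\ne\pm p$. We may assume that neither $x$ nor $-x$ is free and, after changing the sign of $x$, that $y=\tau(x)\ne\pm p$. The two zigzags from $x$ end at distinct points of the closed half circle from $-y$ to $y$. This half circle contains only one of $\pm p$, so there is a third free point.

(3) Suppose there are zigzags of unbounded length, which we may assume begin with a forward step. Choose a homogeneous family of disjoint triples $(j',a,j)=(x_{2r-1},x_{2r},x_{2r+1})$, and fix a triple in its middle. Let $b$ be the first point of the frame.

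By (1), all points of odd index are ahead of $a$. Since $(a,j)$ is a tangent, those other than $j$ lie on one side of $aj$. Thus $d_j\in\spn(\bar a,\bar j,\bar b)$. In the same way, the tangent $(j',-a)$ gives $d_a\in\spn(\bar a,\bar j',\bar b)$. This tangent also puts the earlier and the later points of odd index on opposite sides of $j'a$. Hence $\bar j\in\spn(\bar a,\bar j',\bar b)$, and the two spans coincide. Now $a$ and $j$ are both apexes of $(a,j,b)$, contrary to Lemma~\ref{l:apex}.
\end{proof}

\section{Sets with many common neighbors}\label{s:common}

Throughout this section, $T=(t_p)$ is a homogeneous family of distinct nodes, and $S$ is a set of other nodes \emph{dominated} by $T$. This means that each node of $S$ is adjacent to all but at most one member of $T$. A \emph{$T$-frame} is a frame $(t_p,t_q)$ with $p<q$. By the pigeonhole principle, every bounded subset of $S$ has a $T$-frame. The set $S$ itself need not have one, but we will show that the bound of Lemma~\ref{l:zigzag}(2) still holds.

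\begin{lemma}\label{l:exists}
Let $(a_r,j_r)$ be a matching family in $S$. Then the triple $(a,j,t)$ has exactly one apex. If it is $j$, then in every $T$-frame for $\{a_{r-1},a_r,a_{r+1},j_r\}$ the tangent of $a_rj_r$ starts at $\pm a_r$.
\end{lemma}

\begin{proof}
Suppose that neither $a$ nor $t$ is an apex. Expand $a_{r\pm1}$ as in \eqref{e:coords}, with $x=a_r$ and $y=j_r$. Since $t$ is not an apex, $\alpha\to1$ for both points. Since $a$ is not an apex, they lie on opposite sides of $a_rj_r$. A tangent starting at $\pm j_r$ would put all points with $\alpha>0$ on one side, so the tangent starts at $\pm a_r$. If $j$ were not an apex either, the tangent would also start at $\pm j_r$, which is absurd.
\end{proof}

\subsection{Steep pairs}
For points of $S$, write $x\succ y$ if $(x-y)/\|x-y\|$ is within $1/100$ of $d_t$. A double pair is \emph{steep} if it has points $x\succ y$. We then call $x$ and $-y$ \emph{high}, and we call $y$ and $-x$ \emph{low}. By Lemma~\ref{l:apex}, if $t$ is the apex of $(x,y,t)$, then $xy$ is steep.

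\begin{lemma}\label{l:steep}
\leavevmode
\begin{enumerate}
\item No point is both high and low. In a $T$-frame, if $[x,y]$ is an edge with $x\succ y$, then the arc between $x$ and $y$ does not contain both a high and a low point.
\item If the steep pairs in $S'\subseteq S$ have matching number $\nu$, then there are at most $2|S'|-\nu/2$ of them.
\item In a matching family of steep pairs $x_r\succ y_r$, we have $d_t\parallel\bar x-\bar y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y'$ be low, with partner $x'\succ y'$, and put $\psi=\varphi_{y',-x'}$. Since $\psi(x'-y')=-2$ and $\|x'-y'\|\le8$, we have $\psi(v)<-1/5$ for all $v$ within $1/100$ of $d_t$. As $\psi$ is maximal at $y'$, this point is not high.

After replacing $(x,y)$ by $(-y,-x)$ if necessary, we have $\varphi_{x,y}(d)<0$. Suppose $y'$ lies between $x$ and $y$. By Lemma~\ref{l:side}, $y'=\alpha x+\beta y+\gamma t+\zeta d$ with $\alpha,\beta,\zeta>0$, where $t$ is the first point of the frame. Let $\theta=\varphi_{y,\pm t}$, with the sign of $\gamma$. By (H4), $\theta(v)>-1/50$ for all $v$ within $1/100$ of $d_t$. So $\theta-\psi$ is positive on $x-y$ and $d$, and it is nonnegative on $y$ and $\gamma t$. This gives $\theta(y')>\psi(y')=1$, which is impossible.

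(2) We claim that in the graph of steep pairs of $S'$, no node $x$ has four neighbors of degree at least $3$. Otherwise take a $T$-frame for the at most $13$ nodes involved, and divide its circle into maximal runs of high and of low points. By (1), the points of a steep pair lie in consecutive runs, and one of them is the end of its run facing the other. So a point of degree at least $3$ is an end of its run facing a run with at least two points.

The four neighbors of $x$ must therefore be the four ends of the two runs next to its own. Since $x$ is joined to both far ends, it forms a run by itself. But then the two near ends have degree at most $2$. This proves the claim.

Let $Y$ be the set of nodes of degree at least $3$, and let $e_0$ be the number of steep pairs avoiding $Y$. There are at most $2|S'\setminus Y|-e_0+\frac32|Y|$ steep pairs, and $\nu\le e_0+|Y|$.

(3) By (H4), both $\varphi_{y,t}(x)$ and $\varphi_{y,-t}(x)$ have positive limits. This excludes $d_y\parallel\bar x\pm\bar t$ and $d_t\parallel\bar x+\bar y$. Likewise, $x$ is not an apex. Now apply Lemmas~\ref{l:apex} and~\ref{l:exists}.
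\end{proof}

\subsection{The bound $2|S|-3$}

\begin{proposition}\label{p:common}
Let $S$ be dominated by $T$, with $|S|\ge2$.
\begin{enumerate}
\item We have $e(S)\le2|S|-3$.
\item Let $W_0\subseteq S$ be bounded. Suppose that some non-double pair in $W_0$ has a tangent in every $T$-frame for every bounded subset of $S$ containing $W_0$. Then $e(S)\le2|S|-4$.
\item Suppose that $S$ is unbounded and $e(S)\ge2|S|-O(1)$. Then $S$ contains a node $w$ and a homogeneous family $(a_r,j_r)$ in which $a$ is moving and $a_r$ is adjacent to $w$ and to $j_r\ne w$. Moreover, either $j$ is constant, or $j$ is moving and is the apex of $(a,j,t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume throughout that $e(S)\ge2|S|-O(1)$. Call a non-steep double pair $aj$ \emph{directed}, with tail $a$, if there are two \emph{witnesses} $a',a''\in S$ such that its tangent starts at $\pm a$ in every $T$-frame for $\{a,j,a',a''\}$. Every node is the tail of at most two directed pairs. By Lemma~\ref{l:exists}, the double pairs that are neither steep nor directed contain no unbounded matching. So some bounded set $W$ meets all of them.

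For a bounded set $U\subseteq S$, let $\out_U(a)$ consist of the neighbors of $a$ in $U$ and the heads of the directed pairs with tail $a$. Then
\begin{equation}\label{e:out}
|\out_U(a)|\le2\quad\text{for all but boundedly many } a\in S.
\end{equation}
Otherwise, take $2|U|+1$ exceptions outside $U$, and a $T$-frame for them, $U$, and the relevant heads and witnesses. At most $2|U|$ tangents start in $U$. So three tangents start at one of the exceptions, which is impossible.

\emph{Step 1: the steep pairs have bounded matching number.} Let $X$ consist of the nodes outside $W$ that are tails of directed pairs or form a non-steep double pair with a node of $W$. Suppose there is a matching family of steep pairs $x_r\succ y_r$ with $x_r\in X$. Let $x_rj_r$ be a pair showing that $x_r\in X$, and make the triples homogeneous. Take a $T$-frame for seven triples and their witnesses. For at least five of them, the tangent of $x_rj_r$ starts at $\pm x_r$.

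We have $d_t\notin\spn(\bar x,\bar j,\bar t)$, and $d_t\parallel\bar x-\bar y$ by Lemma~\ref{l:steep}(3). So all the $y_s$ are below $x_rj_r$. For each of the five indices $r$, they are therefore all ahead of $x_r$ or all behind it. Keep three indices with the same alternative, say ahead. For one of them, $x_r$ is not the foremost $x$ and $y_r$ is not the hindmost $y$. The arc between $x_r$ and $y_r$ then contradicts Lemma~\ref{l:steep}(1).

Hence some bounded $W'\supseteq W$ meets every steep pair that meets $X$. Put $X'=X\setminus W'$. With $O(1)$ exceptions, every double pair is either a steep pair in $S\setminus X'$ or joins some $a\in X'$ to $\out_{W'}(a)$. By \eqref{e:out} and Lemma~\ref{l:steep}(2), $e(S)\le2|S|-\nu/2+O(1)$, where $\nu$ is the matching number of all steep pairs. So $\nu$ is bounded.

\emph{Step 2: proof of (1) and (2).} Enlarge $W$ so that it meets all steep pairs, contains $W_0$, and has at least two nodes. Draw arrows from each $a\notin W$ to $\out_W(a)$. Every double pair not inside $W$ receives exactly one arrow. Let $S_0$ consist of $W$ and the nodes of out-degree greater than $2$. Let $S_i$ be the set of nodes reachable from $S_0$ along at most $i$ arrows. Each $S_i$ is bounded.

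Put $\ell=2\rho(2|W|+1)$, and take a $T$-frame for $S_{\ell+1}$ and the witnesses of its directed pairs. Call a node \emph{special} if it is the second entry of a tangent starting in $W$. There are at most $2|W|$ special nodes. So for some $i\le\ell-2\rho$, none lies in $S_{i+2\rho}\setminus S_i$. Put $U=S_{i+2\rho}$. Let $\Gamma$ consist of the double pairs inside $W$, the arrows with tail in $U$, and, in case (2), the additional pair.

All chosen tangents of $\Gamma$ start in $U$. Each step of a zigzag in $\Gamma$ either follows an arrow or leads from $W$ into $S_i$. By Lemma~\ref{l:zigzag}, applied with two nodes of $W$, there are three free points in $U$. Thus $\Gamma$ has at most $2|U|-3$ edges. There are at most $2|S\setminus U|$ other double pairs, so (1) and (2) follow.

\emph{Step 3: proof of (3).} All but boundedly many nodes have out-degree exactly $2$. Suppose the in-degrees are bounded. Then there is a node from which paths of at most $\rho+1$ arrows avoid $W$ and visit only nodes of out-degree $2$. In a $T$-frame for these paths and their witnesses, a zigzag from that node has more than $\rho$ steps. This contradicts Lemma~\ref{l:zigzag}(3).

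So some node $w$ has unboundedly many in-neighbors $a_r$, each with a second out-neighbor $j_r$. Make this family homogeneous. If $j$ is moving, then $a_rj_r$ is directed with tail $a_r$, so $j$ is the apex by Lemma~\ref{l:exists}.
\end{proof}

\section{Matchings}\label{s:matchings}

Let $(a_r,j_r)$ be a matching family that is jointly homogeneous with $T$ and adjacent to all of $T$. Assume that $t$ is not the apex of $(a,j,t)$. We say that $a$ \emph{moves toward} $j$ if, in $T$-frames, $a_q$ lies between $a_p$ and $j_r$ whenever $p<q$. Since $\bar a,\bar j,\bar t,d_t$ are independent, $a$ moves toward exactly one of $\pm j$.

\begin{lemma}\label{l:toward}
Suppose that $a$ moves toward $j$.
\begin{enumerate}
\item For $p<q$, every $r$, and every $t\in T$ other than the first and last, $\varphi_{\pm t,j_r}(a_q-a_p)>0$.
\item If $j$ is the apex, then $j$ moves toward $a$. Moreover, $[a_q,j_r]$ is not an edge for $q>r$, and $[a_q,-j_r]$ is not an edge for $q<r$.
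\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $t'\in T\setminus\{t\}$ and $a\in\{a_p,a_q\}$, write $t'=\alpha t+\beta j_r+\gamma a+\zeta(a_q-a_p)$. The vectors $j_r$ and $a_q-a_p$ lie on the same side of $\spn(t,t',a)$, so $\beta\zeta<0$. By (H3), $\alpha>0$, and $\beta$ has opposite signs for $t'$ before and after $t$. Thus, on the circle defined by $(a_p,a_q)$, each of the two arcs between $\pm t$ and $j_r$ contains a point $\pm t'$ that is below $tj_r$ as seen from both $a_p$ and $a_q$. Now apply Lemma~\ref{l:side}.

(2) Work in a $T$-frame for several tuples, with $j$ ahead of $a$. By Lemma~\ref{l:exists} and (H3), after exchanging above and below if necessary, each $(a_r,j_r)$ is a tangent. Let $r<q$. Both $a_q$ and $j_q$ are below $a_rj_r$. If $j_r$ were between them, it would be above $a_qj_q$, which is false. So $j_q$ lies between $a_q$ and $j_r$, and $j$ moves toward $a$.

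Since $j_r$ is below $a_qj_q$, the point $j_q$ is above $a_qj_r$. The point $a_{q+1}$ is below $a_qj_q$, and hence below $a_qj_r$, because neither $a$ nor $t$ is an apex. So the arc between $a_q$ and $j_r$ is not one-sided, and $[a_q,j_r]$ is not an edge. Reversing the indices makes $a$ move toward $-j$, which gives the last claim.
\end{proof}

\begin{proposition}\label{p:twomatchings}
Let $(a_r,j_r)$ and $(b_s,k_s)$ be jointly homogeneous matching families such that each node of the first is adjacent to each node of the second. Then one of the families contains a void pair.
\end{proposition}

\begin{proof}
Suppose not. We use each of $b$ and $k$ in the role of $t$.

First suppose that neither $b$ nor $k$ is the apex of its triple with $a,j$. If both triples had the same apex, say $j$, then $\bar a\pm\bar b\parallel\bar a\pm\bar k$. This contradicts the independence of $\bar a,\bar b,\bar k$. So we may assume that $j$ is the apex of $(a,j,b)$, that $a$ is the apex of $(a,j,k)$, and that $a$ moves toward $j$ with respect to $b$. By Lemma~\ref{l:toward}(2) and the absence of void pairs, $[a_q,j_r]$ is an edge for $q<r$. The same lemma then shows that, with respect to $k$, the coordinate $j$ moves toward $-a$, and hence $a$ moves toward $-j$.

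Use the circle defined by $(a_1,a_2)$, with $j=j_3$ and a middle tuple $(b,k)$. By (H3), sides agree from $a_1$ and $a_2$. Lemma~\ref{l:toward}(1) gives $\varphi_{\pm b,j}(a_2-a_1)>0>\varphi_{\pm k,j}(a_2-a_1)$. Choose the signs of $b,k$ so that $j$ is ahead of both. If $k$ is between $b$ and $j$, then Lemma~\ref{l:side} puts $k$ below $bj$ and $-b$ above $kj$. Otherwise it puts $b$ above $kj$ and $-k$ below $bj$. Both cases contradict \eqref{e:exchange}.

So one of $b,k$, say $b$, is the apex of its triple with $a,j$. Choose signs so that $a_q\succ j_r$ with respect to $b$. By Lemma~\ref{l:steep}(1), each edge $[a_q,j_r]$ joins a point to the nearest point of the other coordinate in one of the two directions. So five $a$'s and five $j$'s span at most $20$ such edges. By (H3), $[a_q,j_r]$ is therefore not an edge for any $q\ne r$, and hence $[a_q,-j_r]$ always is. By Lemma~\ref{l:toward}(2), $k$ must then be the apex of $(a,j,k)$, and the argument just given excludes $d_k\parallel\bar a+\bar j$. Treating the second family in the same way, we obtain, for suitable signs,
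\[
d_b\parallel d_k\parallel\bar a-\bar j,\qquad d_a\parallel d_j\parallel\bar b-\bar k .
\]
The vectors $\bar a,\bar j,\bar b,\bar k$ form a basis, since otherwise $a$ would be a second apex of $(a,j,b)$.

Choose two points from each of the four coordinates so that $b-b'$, $j-j'$, $k-k'$, $a'-a$ have the limiting directions of $\bar j-\bar a$, $\bar k-\bar b$, $\bar a-\bar j$, $\bar b-\bar k$, respectively. Consider the four differences
\[
\varphi_{a,b}-\varphi_{j,b'},\qquad\varphi_{j,b'}-\varphi_{j',k},\qquad\varphi_{j',k}-\varphi_{a',k'},\qquad\varphi_{a',k'}-\varphi_{a,b}.
\]
Divide them by the largest of their norms, and let $\delta_1,\dots,\delta_4$ be the limits. These sum to zero and are not all zero. The first difference is positive on $a,b$ and negative on $j,b'$. Thus $\delta_1(\bar b)=0$, $\delta_1(\bar a)\ge0\ge\delta_1(\bar j)$ and $\delta_1(\bar j-\bar a)\ge0$. So $\delta_1$ vanishes on all basis vectors except possibly $\bar k$. Likewise, $\delta_2,\delta_3,\delta_4$ vanish on all except possibly $\bar a,\bar b,\bar j$, respectively. As their sum is zero, all four vanish, a contradiction.
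\end{proof}

The next proposition says that, for counting purposes, a moving neighbor of $a$ is as good as a constant one.

\begin{proposition}\label{p:virtual}
Let $(a_r,j_r)$ and $T$ be as at the start of this section, with apex $j$ and with no void pair $a_qj_r$. Let $w$ be adjacent to all $a_r$ and to all of $T$. Let $R\not\ni w$ be a bounded set adjacent to all $a_r$ and all $j_r$. Then $e(R\cup\{w\})\le|R|$.
\end{proposition}

\begin{proof}
We may assume joint homogeneity over $R\cup\{w\}$, and that $a$ moves toward $j$. Put $H=\spn(\bar a,\bar j,\bar t)$, so $d_a,d_t\notin H$. In a $T$-frame for several tuples and $w$, some node $a_r$ is the start of the tangents of both $a_rj_r$ and $a_rw$. By Lemma~\ref{l:two}, modulo $\spn(a_r,t)$ the lines of $j_r$ and $w$ separate those of $a_{r+1}-a_r$ and $t'-t$. If $\bar w\in H$, the first two lines would have the same limit, forcing $d_a$ or $d_t$ into $H$. Hence $\bar w\notin H$.

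Put $j=j_3$. By Lemma~\ref{l:toward}(2), $[j,a_2]$ and $[j,-a_4]$ are edges. We use the circle defined by $(a_2,a_4)$, with $d=a_4-a_2$. By (H3), this is a frame for $R\cup\{w\}$ together with three middle members of $T$. Choose one of these, $t$, such that the tangent of $tw$ starts at $\pm t$. Represent each node of $R\cup\{w,t\}$ by its point behind $j$, and order these points from $-j$ to $j$. Sides involving $j$ may differ as seen from $a_2$ and from $a_4$. However, they agree from $a_1$ and $a_2$, and they agree from $a_4$ and $a_5$.

\emph{Claim 1. As seen from both $a_2$ and $a_4$, a point $u>t$ is below $tj$, and a point $u<t$ is above $tj$.}

By Lemmas~\ref{l:toward}(1) and~\ref{l:side}, this holds from at least one of them. If $\bar u\notin H$, the two views agree. If $\bar u\in H$, then $u\ne w$, so $\spn(\bar a,\bar u,\bar j)=H\not\ni d_a$. The cyclic order of $\pm t,\pm u,\pm j$ is then the same for all pairs $(a_p,a_q)$. Applying the two lemmas to $(a_1,a_2)$ and to $(a_4,a_5)$ gives both views.

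\emph{Claim 2. If $x<y$ form a double pair, then $\varphi_{-x,y}(d)<0$.}

Suppose not. The point $j$ lies between $y$ and $-x$. By Lemma~\ref{l:side} and \eqref{e:exchange},
\begin{equation}\label{e:bad}
\text{$y$ is above $xj$ as seen from $a_2$ or from $a_4$.}
\end{equation}
If $x\le t\le y$, this contradicts Claim 1. Reversing the circle if necessary, we may therefore assume that $t<x<y$.

Suppose $y=w$. The case just treated gives $\varphi_{-t,w}(d)<0$, and so $\varphi_{t,w}(d)<0$ by the choice of $t$. Then $x$ is above $tw$, so $-t$ is above $xw$. As $-t$ lies between $w$ and $-x$, we get $\varphi_{-x,w}(d)<0$, a contradiction.

Suppose $y\ne w$. Then $[j,-y]$ is an edge, and both $-t$ and $-x$ lie between its ends. By Claim 1, $-t$ is below $yj$ in both views. Two applications of Lemma~\ref{l:side} show that $-x$ is below $yj$ in at least one view. Equivalently, $y$ is below $xj$ in that view. If $\bar a,\bar x,\bar y,\bar j$ are independent, the two views agree, and this contradicts \eqref{e:bad}.

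Otherwise $\spn(\bar a,\bar x,\bar y)=\spn(\bar a,\bar y,\bar j)=:H'$. If $d_a\in H'$, then Lemma~\ref{l:apex} gives $\bar y\pm\bar x=\lambda(\bar y\pm\bar j)$ for some signs and some $\lambda$. In the norm whose unit ball is the limit of $P$, both sums have length $2$, so $|\lambda|=1$. The value $\lambda=-1$ would give $\bar x$ length $3$, so $\bar x=\pm\bar j$. This is impossible, since $x$ is either adjacent to $j$ or equal to $w$. For the same reason, $\bar a,\bar x,\bar j$ span $H'$. Thus $d_a\notin H'$, and the cyclic order of $\pm t,\pm x,\pm y,\pm j$ is the same for all pairs $(a_p,a_q)$. We can therefore repeat the previous paragraph for $(a_1,a_2)$ and for $(a_4,a_5)$. It puts $y$ below $xj$ in both views, contrary to \eqref{e:bad}. This proves Claim 2.

By Claim 2, the tangents of all double pairs in $R\cup\{w\}$ start in the half circle ahead of $j$. This half circle contains $|R|+1$ points of $R\cup\{w\}$. If one of them is not free, then one of its two zigzags stays in the half circle. So at least one of them is free, and $e(R\cup\{w\})\le|R|$.
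\end{proof}

\section{Proof of the upper bound}\label{s:proof}

By Proposition~\ref{p:construction}, Theorem~\ref{t:main} follows once we rule out a sequence of generic polytopes with $n\to\infty$ and $e(V)-\omega>F(n)$. Suppose that such a sequence exists.

\subsection{Stability}
Deleting a node destroys no edge between the remaining points. Delete one or two nodes at a time for as long as this increases $e(V)-\omega-F(n)$. This quantity is at most $n^2$, so $n$ remains unbounded. Let $\delta(v)$ be the number of double pairs at $v$ minus the number of void pairs at $v$. We have $F(n)-F(n-1)=\lfloor n/2\rfloor+1$ and $F(n)-F(n-2)=n+1$. So, after these deletions,
\begin{equation}\label{e:degree}
\delta(v)>n/2\ \text{ for all }v,\qquad \delta(u)+\delta(v)\ge n+2\ \text{ for adjacent }u,v.
\end{equation}

By Lemma~\ref{l:sparse}, the graph of double pairs contains no $K_{m,m,m}$, for some fixed $m$. The Erd\H{o}s--Simonovits stability theorem~\cite{Si} states that such a graph with at least $n^2/4$ edges can be made bipartite by deleting $o(n^2)$ edges. Take a maximum cut. Its sides have size $n/2+o(n)$, and only $o(n^2)$ pairs across it are not double.

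Let $W$ be the set of nodes with at least $n/100$ neighbors on their own side, and hence on both sides. Then $W$ is bounded. Otherwise, by averaging, some $m$ of its nodes would have $\Omega(n)$ common neighbors on each side, and these would contain a $K_{m,m}$.

Let $A$ and $B$ be the two sides with $W$ removed. For $v\in A$, let $h(v)$ be its number of neighbors in $A$. Let $\mu(v)$ be its number of non-neighbors in $B$ plus the number of void pairs at $v$. Define $h$ and $\mu$ on $B$ symmetrically. By \eqref{e:degree}, $\mu\le n/100+o(n)$. Applying Lemma~\ref{l:sparse} with randomly chosen nodes of the other side gives a constant $c$ such that
\begin{equation}\label{e:linear}
e(U)\le c|U|\quad\text{whenever }U\subseteq A\text{ or }U\subseteq B.
\end{equation}
In particular, each side has a node with bounded $h$. So \eqref{e:degree} gives $|A|,|B|=n/2+O(1)$ and $\mu\le h+O(1)$. Hence $\sum_v\mu(v)=O(n)$.

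Call a subset of a side \emph{clean} if $\mu$ is bounded on it. A \emph{cluster} is an unbounded clean set $T$ whose members have the same neighbors in $W$ and on their own side. We always pass to a homogeneous subfamily whose sets of non-neighbors on the other side form a sunflower. The set $S_T$ of all nodes with a neighbor in $T$ is then dominated by $T$. It differs from the other side in only boundedly many nodes.

\begin{lemma}\label{l:oneside}
At least one of $A$ and $B$ has bounded matching number.
\end{lemma}

\begin{proof}
Suppose both contain unbounded matchings. Call a side \emph{tame} if it contains an unbounded matching with a clean set of nodes.

Consider a side that is not tame, and let $Y$ be the set of nodes of a maximum matching in it. All but $o(|Y|)$ pairs of this matching have an end at which $\mu$, and hence $h$, is unbounded. In particular, $|Y|=o(n)$. By \eqref{e:linear}, the set $Y'$ of nodes outside $Y$ with $h>2c$ has size at most $|Y|$, so $e(Y\cup Y')=O(|Y|)$. It follows that unboundedly many nodes of $Y$ have unboundedly many neighbors on this side with $h\le2c$. These neighbors form a clean set.

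Thus each side, tame or not, contains a matching family whose first coordinate is clean. Such a family has no void pair between its two coordinates, and these are the only void pairs used in the proof of Proposition~\ref{p:twomatchings}. If one side is tame, we take both of its coordinates clean. Joint homogeneity then makes the two families completely adjacent, and that proof gives a contradiction. So neither side is tame.

Choose $j\in A$ with an unbounded clean set of neighbors in $A$. We may assume that their sets of non-neighbors in $B$ form a sunflower, with bounded kernel $K$. They then dominate $(B\setminus K)\cup\{j\}$. Since $j$ has at least $0.9|B|$ neighbors in $B$, Proposition~\ref{p:common}(1) gives $e(B\setminus K)\le1.1|B|+O(1)$. A set $Y$ of size $o(n)$ meets all double pairs in $B$. So $\Omega(n)$ nodes of $B\setminus Y$ have bounded $\mu$ and at most one neighbor in $B\setminus K$. Their neighborhoods in $B\cup W$ take only $o(n)$ values. Hence $B$ contains a cluster $T$. By symmetry, $A$ contains a cluster $I$.

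Applying \eqref{e:degree} to adjacent members of $I$ and $T$ gives $|S_I|+|S_T|\ge n+2$. On the other hand, $|S_I\cap S_T|\le2$, since otherwise $S_T$ would contain a $K_{3,4}$, contrary to Proposition~\ref{p:common}(1). So $S_I\cup S_T=V$ and $|S_I\cap S_T|=2$. Let $M$ be the number of non-double pairs between $S_I\setminus S_T$ and $S_T\setminus S_I$. Then
\[
F(n)<e(V)-\omega\le\tfrac14(n-2)^2+2(n+2)-6-M-\omega ,
\]
so $M+\omega$ is bounded. Therefore $\mu$ is bounded outside a bounded set. This makes both sides tame, a contradiction.
\end{proof}

\subsection{The exact count}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:oneside}, we may assume that removing boundedly many nodes from $B$ leaves an independent set $J$. This set is clean, and the degrees of its nodes are $n/2+O(1)$. Choose a cluster $T\subseteq J$ among the nodes of the largest degree that occurs unboundedly often in $J$. Put $S=S_T$.

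The set $S$ is disjoint from $J$, and all but boundedly many nodes of $J$ have degree at most $|S|$. So there is a bounded set $R\subseteq V\setminus(S\cup T)$ such that every node outside $S\cup R$ has degree at most $|S|$. Let $M$ be the number of non-double pairs between $R$ and $S$. Then
\[
e(V)\le|S|(n-|S|)+e(S)+e(R)-M .
\]
Since $F(n)\ge|S|(n+2-|S|)-3$, we conclude that
\begin{equation}\label{e:final}
e(R)-M\ \ge\ 1+\omega+\bigl(2|S|-3-e(S)\bigr).
\end{equation}
The last term is nonnegative by Proposition~\ref{p:common}(1). Hence $M$, $\omega$ and $2|S|-e(S)$ are bounded.

Take $w$ and $(a_r,j_r)$ from Proposition~\ref{p:common}(3), and make this family jointly homogeneous with $T$ over $R\cup\{w\}$. Its moving nodes are then adjacent to all of $R\cup T$, and no two of them form a void pair. If $j$ is moving, Proposition~\ref{p:virtual} gives $e(R)+|R|-M\le|R|$. This contradicts \eqref{e:final}.

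So $j$ is a constant node $w'$. Choose the signs of $w,w'$ so that the $a_r$ lie between them in $T$-frames. Let $W_0=\{w,w',a_1,\dots,a_6\}$, and consider any $T$-frame for a set containing $W_0$. At most four tangents start at $\pm w,\pm w'$, so Lemma~\ref{l:two} applies to one of $a_1,\dots,a_5$. This has two consequences:
\begin{enumerate}
\item[(i)] in every such $T$-frame, the arc between $w$ and $w'$ is one-sided;
\item[(ii)] by (H3), for every $t\in T$, the vector $a_2-a_1$ is, modulo $\spn(a_1,t)$, a combination of $w,w'$ with coefficients of opposite signs.
\end{enumerate}

Now $(a_1,a_2)$ is a frame for $R\cup\{w,w'\}$ together with five members of $T$, and Lemma~\ref{l:two} applies to one of these five. By (ii), that node has a point between $w$ and $-w'$. So, in this frame, the arc between $w$ and $-w'$ is one-sided.

If $[w,w']$ were an edge, the pair $ww'$ would therefore have a tangent in this frame. Lemma~\ref{l:zigzag}(2), applied to $R\cup\{w,w'\}$, would give
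\[
e(R)+2|R|-M+1\le2(|R|+2)-3 ,
\]
contrary to \eqref{e:final}. So $[w,w']$ is not an edge. The same count without the pair $ww'$ gives $e(R)-M\le1$. By \eqref{e:final}, we get $\omega=0$ and $e(S)=2|S|-3$.

Since $\omega=0$, the segment $[w,-w']$ is an edge. Together with (i), this shows that the non-double pair $ww'$ has a tangent in every $T$-frame for a set containing $W_0$. Proposition~\ref{p:common}(2) gives $e(S)\le2|S|-4$. This contradiction completes the proof.
\end{proof}

\section{Future directions}\label{s:future}

The formula in Theorem~\ref{t:main} is correct for $n=4$ and fails for $n=5$. We do not know of any other exception.

\begin{question}
Does Theorem~\ref{t:main} hold for every $n\ge6$?
\end{question}

Our proof allows a maximizer to have a large matching inside one side of the cut. It therefore does not show that all maximizers resemble the polytopes of Section~\ref{s:construction}.

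\begin{problem}
Describe the cs $4$-polytopes with the maximum number of edges.
\end{problem}

Every part of the upper bound uses the geometric symmetry of $P$. A large polytopal cs $3$-sphere exceeding the bound would have a central symmetry whose nonrealizability is visible from the $f$-vector alone. By~\cite[Section 3.4]{HY}, its realization space would not be contractible.

\begin{question}
Are there arbitrarily large polytopal cs $3$-spheres with $2n$ vertices and more than $\lfloor 3n^2/2\rfloor+n-4$ edges?
\end{question}

\end{document}
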